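\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}

\title[A Wegner estimate for the Poisson Hamiltonian]{A Wegner estimate for Schr\"odinger operators with repulsive Poisson potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In $\R^d$, $d\geq 1$, we consider the Schr\"odinger operator whose potential is the sum of the translates of a function $u\geq 0$ by the points of a Poisson process. The function $u$ is bounded, compactly supported, bounded away from zero near the origin, and nonincreasing along rays. We prove that, for every intensity, the integrated density of states is absolutely continuous, and locally Lipschitz continuous in $(0,\infty)$. This follows from a Wegner estimate which is linear both in the volume and in the length of the energy interval.

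The main tools are an integration by parts formula along dilations, and a bound for the number of eigenvalues that cross a given level when one impurity moves. The latter needs no monotonicity.
\end{abstract}

\maketitle

\section{Introduction}

Let $\omega$ be a Poisson point process in $\R^d$, $d\geq 1$, with constant intensity $\rho>0$. Given a single site potential $u\geq 0$, the Poisson Hamiltonian is the self-adjoint operator in $L^2(\R^d)$
\begin{equation}
\label{model}
H_\omega=-\Delta+V_\omega,\qquad V_\omega(x)=\sum_{X\in\omega}u(x-X).
\end{equation}
It is the basic model for an electron among identical impurities in an amorphous medium. Its integrated density of states is
$$N(E)=\E\,\Tr\big(\one_Q\,\one_{(-\infty,E]}(H_\omega)\,\one_Q\big),\qquad Q=[0,1]^d,$$
see e.g. \cite{PF}.

We address the question whether the measure $dN$ has a locally bounded density. When the impurities sit on a lattice and carry independent coupling constants with bounded density, this is Wegner's estimate \cite{W,CHK}, and it is proved by averaging over the couplings. In \eqref{model} there are no couplings. The only continuous variables are the positions of the impurities, and the operator is not monotone in them. To our knowledge, for $d\geq 2$ it has remained open whether $N$ is absolutely continuous, and even whether it is H\"older continuous. We answer these questions for repulsive impurities, in the following sense.

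\begin{Hypothesis}
\label{Hyp}
The function $u:\R^d\to[0,\infty)$ is Borel measurable, and
\begin{enumerate}
\item $u$ is bounded and has compact support;
\item $u$ has a positive lower bound in a neighborhood of the origin;
\item $u(tx)\geq u(x)$ for every $x\in\R^d$ and $t\in(0,1]$.
\end{enumerate}
\end{Hypothesis}

No continuity is required. Radial nonincreasing bumps are allowed, and so are the positive multiples of the characteristic function of a convex body around the origin.

\begin{Theorem}
\label{main}
Let $d\geq1$, $\rho>0$, and let Hypothesis \ref{Hyp} hold. For every $E_+>0$ there is $C>0$ such that
$$N(b)-N(a)\leq C\,a^{-d-2}\,(b-a),\qquad 0<a<b<E_+.$$
Consequently $N$ is absolutely continuous on bounded intervals of $\R$, and its derivative is locally bounded in $(0,\infty)$.
\end{Theorem}

There is no restriction on the size of $\rho$ or of $u$, and localization is not used. The corresponding finite volume estimate is Theorem \ref{Wegner}.

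Our starting point is the way in which Celada and Lunardi \cite[Sect. 3, 4]{CL} treat the image of a Gaussian measure under a Sobolev function $G$. They integrate by parts along a vector field in whose direction the derivative of $G$ does not degenerate, which leads to the integral of a divergence. They also use the coarea formula to pass between densities and integrals over level sets. We use the same two tools, with the Poisson measure in place of the Gaussian one and the eigenvalues in place of $G$. The new difficulty is that the number of eigenvalues grows with the volume, so that estimates for a single eigenvalue are too weak.

Let us describe the argument. We work on a torus of side $L$. Given $f\geq0$ with support in $[a,E_+]$, we call $\Phi(\omega)$ the eigenvalue counting function integrated against $f$. Our vector field dilates the torus together with the points of $\omega$. By Hypothesis \ref{Hyp}(3) it lowers every eigenvalue at a definite rate. Its divergence is $d(\#\omega-\rho L^d)$, and integrating by parts we obtain
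\begin{equation}
\label{parts}
c\,a\int_{L_0}^{2L_0}\E\,\Tr f(H_\omega)\,\frac{dL}{L}\leq C L_0^d\|f\|_{L^1}
+d\rho\int_{L_0}^{2L_0}L^d\,\E\big[\Phi(\omega)-\Phi(\omega+\delta_0)\big]\,\frac{dL}{L}.
\end{equation}

The last expectation is the spectral shift due to one more impurity. The general bounds for spectral shifts, such as those of \cite{CHN}, are not linear in $\|f\|_{L^1}$, and two further steps are needed. First, a fixed number $M$ of impurities, suitably spread, raise the spectrum more than $M+1$ impurities placed close together. Hence the insertion of a point may be traded for displacements of the points that are already there. Second, when a point moves, the coarea formula reduces the shift to the number of eigenvalues that cross a level. In Section \ref{sect:levels} we show that the number of fast crossings is bounded. The slow crossings contribute a small multiple of the left hand side of \eqref{parts}, and are absorbed.

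Earlier work on \eqref{model} was mostly directed to Lifshitz tails \cite{PF} and to localization. The latter was proved by Stolz \cite{S} for $d=1$, and by Germinet, Hislop and Klein \cite{GHK} at the bottom of the spectrum for every $d$. Following Bourgain and Kenig \cite{BK}, the paper \cite{GHK} dispenses with an a priori Wegner estimate and proves a much weaker substitute, scale by scale. Methods of this type give a logarithmic modulus of continuity in the region of localization \cite{GK}. A logarithmic modulus at all energies holds for arbitrary bounded potentials if $d\leq3$ \cite{BKl}. The results on higher regularity in the continuum \cite{DKM} require both coupling constants and localization.

Vector fields in the space of the random parameters were introduced in this subject by Klopp \cite{K}; see also \cite{HK}, and \cite{KLNS} for random displacements near the spectral edge. A condition like Hypothesis \ref{Hyp}(3) occurs in the breather model \cite{CHM}, where each impurity has its own random dilation parameter. The idea of discarding the regions where an eigenfunction is small compared with its size nearby is close to the use of dominating cubes in \cite{RV}.

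Some questions remain open. We do not treat attractive impurities, nor nonnegative ones that violate Hypothesis \ref{Hyp}(3). We do not prove that the density is continuous. Near the edge $E=0$ we only show that it belongs to $L^p$ for every finite $p$.

\section{Notation and preliminaries}
\label{sect:prel}

After a change of the unit of length we may assume that $u$ vanishes for $|x|\geq1/2$, and that there are positive $u_0,u_1,r_0$, with $r_0\leq 1/4$, such that $u\leq u_1$ everywhere and $u(x)\geq u_0$ for $|x|<2r_0$. We fix $E_+>0$. Unless otherwise stated, $C$ and $c$ denote positive constants that depend only on $d,\rho,u_0,u_1,r_0,E_+$. All of them may be chosen locally uniformly with respect to $\rho\in(0,\infty)$.

\subsection{Operators on tori}

For $L\geq12$ we identify the torus $\T_L=\R^d/L\Z^d$ with the cube $[-L/2,L/2)^d$. The open ball of $\T_L$ with center $x$ and radius $r$ is denoted by $B_r(x)$. For every $r>0$ the set $B_r:=B_r(0)$ is a convex subset of the cube.

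A configuration $\omega$ is a finite sum of Dirac masses in $\T_L$, and $\#\omega$ is its total mass. If $y=(y_1,\dots,y_m)$ we write $\delta_y=\delta_{y_1}+\dots+\delta_{y_m}$. From now on $H_\omega$ is the operator \eqref{model} in $L^2(\T_L)$. Its eigenvalues, repeated according to multiplicity, are $E_1\leq E_2\leq\dots$, and $(\psi_k)$ is a corresponding orthonormal basis of real eigenfunctions. Whenever parameters are present, we choose the $\psi_k$ as Borel functions of them.

Let $0<a<E_+$ and let $f\geq0$ be continuous, with support in $[a,E_+]$. We set $\nu(E,\omega)=\#\{k:E_k<E\}$ and
$$\Phi(\omega)=\int_\R f(E)\,\nu(E,\omega)\,dE=\sum_k\int_{E_k}^\infty f(E)\,dE,
\qquad D(\omega,S)=\sum_kf(E_k)\int_S\psi_k^2\,dx,$$
for Borel sets $S\subset\T_L$. We write $D(\omega)$ for $D(\omega,\T_L)=\Tr f(H_\omega)$. Since $u\geq0$, $\Phi$ does not increase when a point is added. Comparison with the Laplacian gives
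\begin{equation}
\label{crude}
0\leq\Phi(\omega)\leq CL^d\|f\|_{L^1},\qquad 0\leq D(\omega)\leq CL^d\|f\|_\infty.
\end{equation}

\subsection{Poisson measures}

The symbol $\E$ refers to the Poisson process in $\T_L$ with intensity $\rho$. By translation invariance,
\begin{equation}
\label{transl}
\E D(\omega,S)=|S|\,L^{-d}\,\E D(\omega),
\end{equation}
and the number
$$\Xi(L):=\E\big[\Phi(\omega)-\Phi(\omega+\delta_x)\big]\geq0$$
does not depend on $x$. We shall use the Mecke formula \cite[Thm. 4.4]{LP}: for measurable $h\geq0$,
\begin{equation}
\label{Mecke}
\E\sum_{y}h(\omega,y)=\rho^m\,\E\int_{\T_L^m}h(\omega+\delta_y,y)\,dy,
\end{equation}
where the sum runs over the ordered $m$-tuples of distinct points of $\omega$. With $m=1$ it gives
\begin{equation}
\label{div}
\E\big[(\#\omega-\rho L^d)\,\Phi(\omega)\big]=-\rho L^d\,\Xi(L).
\end{equation}

The infinite volume limits are
\begin{equation}
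\label{limit}
\lim_{L\to\infty}L^{-d}\,\E D=\int f\,dN,\qquad \lim_{L\to\infty}L^{-d}\,\E\Phi=\int fN\,dE.
\end{equation}
Indeed, $L^{-d}\E\Tr e^{-tH_\omega}$ is the expectation of the kernel of $e^{-tH_\omega}$ at $(0,0)$. In the Feynman--Kac formula, the paths that stay in $B_{L/2-1}$ give the same contribution as in $\R^d$. The contribution of the other paths tends to $0$, because $V_\omega\geq0$. So the Laplace transforms converge to that of $dN$, and \eqref{limit} follows (cf. \cite{PF}).

\subsection{Dependence on a parameter}

Let $s\mapsto H(s)$ be a $C^1$ family of bounded operators from $H^2$ to $L^2$ of a fixed torus. Assume that each $H(s)$ is a positive multiple of $-\Delta$ plus a real bounded potential. The ordered eigenvalues $E_k(s)$ are locally Lipschitz continuous.

If all of them are differentiable at $s$, the derivatives of those that equal a given number are the eigenvalues of the form $\langle\cdot,H'(s)\,\cdot\rangle$ on the corresponding eigenspace. This is first order perturbation theory \cite[Thm. II.5.4]{Kato}, applied after reduction to the range of a Riesz projection. Moreover, two Lipschitz functions have the same derivative a.e. in the set where they agree. Hence for a.e. $s$ the above forms are multiples of the scalar product, that is,
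\begin{equation}
\label{HF}
\langle\psi_k,H'(s)\psi_l\rangle=E_k'(s)\,\delta_{kl}\qquad\text{whenever }E_k(s)=E_l(s).
\end{equation}
Such values of $s$ are called \emph{regular}.

The next lemma allows us to work with smooth impurities.

\begin{Lemma}
\label{smooth}
There are functions $v_n\in C_c^\infty(\{|x|<1\})$ satisfying Hypothesis \ref{Hyp}(3), with $0\leq v_n\leq u_1$ and $v_n(x)\geq u_0$ for $|x|<r_0$, such that $v_n\to u$ in $L^1$. For each $L$, the numbers $\E D$ and $\E\Phi$ defined with $v_n$ converge to those defined with $u$.
\end{Lemma}

\begin{proof}
For $n\geq3$ let $\widetilde v_n=\max\{u,u_1\one_{\{|x|<1/n\}}\}$. Let $\phi_n$ be a smooth probability density on the $d\times d$ matrices, supported in $\{\|A-I\|\leq1/n\}$, and set
$$v_n(x)=\int\widetilde v_n(Ax)\,\phi_n(A)\,dA.$$
This function is constant near $0$. It is smooth elsewhere, since for $x\neq0$ the law of $Ax$ has a density that depends smoothly on $x$. The bounds, the monotonicity along rays and the convergence in $L^1$ follow from the definition.

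For fixed $\omega$ the potentials converge boundedly in measure, hence strongly as multiplication operators. Since $(1-\Delta)^{-1}$ is compact, the Hamiltonians converge in the norm resolvent sense, and each eigenvalue converges. We conclude by \eqref{crude} and dominated convergence.
\end{proof}

In Sections \ref{sect:levels} and \ref{sect:wegner} we assume that $u$ is one of the functions $v_n$, until we say otherwise. No constant will depend on the derivatives of $u$.

\section{Level sets of the eigenvalues}
\label{sect:levels}

We begin with a general family of local perturbations, and the letter $f$ stands for any nonnegative continuous function with compact support in $\R$. Fix $x_0\in\T_L$. A function that vanishes outside $B_3(x_0)$ is regarded as a periodic function on the cube with center $x_0$ and side $8$. Its Sobolev norms are defined through its Fourier coefficients,
$$\|\varphi\|_{H^j}^2=\sum_\xi(1+|\xi|^2)^j\,|\widehat\varphi(\xi)|^2 .$$

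\begin{Hypothesis}
\label{HypU}
$H(s)=-\Delta+V+U_s$ for $s\in[0,1]$, where $V$ is real and bounded, and $s\mapsto U_s$ is a $C^2$ map into the real bounded functions that vanish outside $B_2(x_0)$. The number $K\geq1$ is such that, for all $s$,
\begin{enumerate}
\item $|V+U_s-E|\leq K$ in $B_4(x_0)$, for every $E$ in the support of $f$;
\item $\big|\int(\partial_s^jU_s)\,\varphi\,\widetilde\varphi\,dx\big|\leq K\|\varphi\|_{H^j}\|\widetilde\varphi\|_{H^j}$ for $j=1,2$ and for all $\varphi,\widetilde\varphi\in H^2$ that vanish outside $B_3(x_0)$.
\end{enumerate}
\end{Hypothesis}

Nothing is assumed about the sign of $\partial_sU_s$, or about the size of $V$ far from $x_0$.

\begin{Proposition}
\label{crossing}
Under Hypothesis \ref{HypU}, for every $\eps\in(0,1]$ we have
\begin{equation}
\label{cross}
\int_0^1\sum_kf(E_k(s))\Big(|E_k'(s)|-\eps\int_{B_4(x_0)}\psi_k(s)^2\,dx\Big)^+ds
\leq C_d\Big(\frac{K^3}{\eps}\Big)^{d+1}\|f\|_{L^1},
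\end{equation}
where $C_d$ depends only on $d$.
\end{Proposition}

\begin{proof}
\emph{Step 1. Reduction to a level set.} We say that a pair $(k,s)$ is \emph{fast} if $s$ is regular and
$$|E_k'(s)|>\eps\int_{B_4(x_0)}\psi_k(s)^2\,dx.$$
Only the fast pairs contribute to \eqref{cross}. We apply the one dimensional coarea formula \cite[Ch. 3]{EG} to each Lipschitz function $E_k$. It shows that the left hand side of \eqref{cross} does not exceed
$$\int_\R f(E)\;\#\{(k,s)\text{ fast}:E_k(s)=E\}\,dE.$$
So it is enough to fix $E$ in the support of $f$ and to show that at most $C_d(K^3/\eps)^{d+1}$ fast pairs lie at the level $E$.

\medskip
\emph{Step 2. Almost orthogonality.} Let $(k_i,s_i)$, $i=1,\dots,n$, be distinct fast pairs at the level $E$. By \eqref{HF} the eigenfunction $\psi_{k_i}(s_i)$ does not vanish identically in $B_4(x_0)$. Let $\phi_i$ be its multiple with norm $1$ in $L^2(B_4(x_0))$. Fix a cutoff function $\chi\in C_c^\infty(B_3(x_0))$ equal to $1$ in $B_2(x_0)$, and set $\varphi_i=\chi\phi_i$. By Hypothesis \ref{HypU}(1) and the interior estimate for the Laplacian,
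$$\|\varphi_i\|_{H^2}\leq C_1K,$$
with $C_1\geq1$ depending only on $d$. Define
$$g_{ij}(s)=\int U_s\,\varphi_i\varphi_j\,dx=\int U_s\,\phi_i\phi_j\,dx .$$
By Hypothesis \ref{HypU}(2), $|g_{ij}''|\leq C_1^2K^3$. By \eqref{HF}, $g_{ii}'(s_i)$ has the sign of $E_{k_i}'(s_i)$, and $|g_{ii}'(s_i)|>\eps$.

Let now $i\neq j$. If $s_i=s_j$, then $g_{ij}'(s_i)=0$, again by \eqref{HF}. If $s_i\neq s_j$, we use that $\phi_i$ and $\phi_j$ have the same eigenvalue:
$$0=\langle H(s_i)\phi_i,\phi_j\rangle-\langle\phi_i,H(s_j)\phi_j\rangle=g_{ij}(s_i)-g_{ij}(s_j).$$
In both cases $g_{ij}'$ has a zero in the closed interval with endpoints $s_i$ and $s_j$.

\medskip
\emph{Step 3. Counting.} Let $\lambda>0$ be given by $\lambda^2=8C_1^2K^3/\eps$, and let $m$ be the number of frequencies $\xi$ with $|\xi|\leq\lambda$. Set
$$n=2m+1,\qquad \tau=\frac{\eps}{2nC_1^2K^3}.$$
We claim that there cannot be $n$ fast pairs at the level $E$ whose parameters $s_i$ lie in an interval $J$ of length $\tau$ and whose derivatives $E_{k_i}'(s_i)$ have the same sign.

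Assume the contrary, say with positive sign, and fix $s_*\in J$. By Step 2, each entry of the matrix $(g_{ij}'(s_*))$ differs by at most $C_1^2K^3\tau=\eps/(2n)$ from the corresponding entry of a diagonal matrix with diagonal entries larger than $\eps$. Define $T:\R^n\to H^2$ by $T\alpha=\sum_i\alpha_i\varphi_i$. Then
\begin{equation}
\label{lower}
\int(\partial_sU_s)_{|s=s_*}\,(T\alpha)^2\,dx\geq\frac\eps2,\qquad|\alpha|=1.
\end{equation}

The trace of $T^*T$ is at most $nC_1^2K^2$. Therefore at most $m$ of its eigenvalues exceed $2C_1^2K^2$, and there is a subspace of $\R^n$ of dimension at least $m+1$ on which $\|T\alpha\|_{H^2}^2\leq2C_1^2K^2|\alpha|^2$. The vanishing of the Fourier coefficients with $|\xi|\leq\lambda$ imposes $m$ real linear conditions on a real function. So our subspace contains a unit vector $\alpha$ such that $T\alpha$ satisfies them. For this $\alpha$, by Hypothesis \ref{HypU}(2), the integral in \eqref{lower} is at most
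$$K\|T\alpha\|_{H^1}^2\leq K\lambda^{-2}\|T\alpha\|_{H^2}^2\leq2C_1^2K^3\lambda^{-2}=\frac\eps4 .$$
This contradicts \eqref{lower}. The negative sign is treated in the same way, and the claim is proved.

The interval $[0,1]$ is covered by at most $2/\tau$ intervals of length $\tau$. Hence there are at most $8m/\tau$ fast pairs at the level $E$. Since $m\leq C_d(K^3/\eps)^{d/2}$, the statement follows.
\end{proof}

We return to the notation of Section \ref{sect:prel}. For a configuration $\omega$ and integers $m,n\geq1$ we set $K_n(\omega)=1+\omega(B_{n+5})$ and
$$O_{m,n}(\omega)=\int_{B_n^m}\int_{B_n^m}|\Phi(\omega+\delta_y)-\Phi(\omega+\delta_z)|\,dy\,dz.$$

\begin{Corollary}
\label{osc}
For every configuration $\omega$ and every $\eps\in(0,1]$,
$$O_{m,n}(\omega)\leq C_m\,n^{2dm+1}\bigg(\Big(\frac{K_n(\omega)^3}{\eps}\Big)^{d+1}\|f\|_{L^1}
+\eps\int_{B_n^m}D(\omega+\delta_x,B_{n+5})\,dx\bigg).$$
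The constant $C_m$ depends also on $m$.
\end{Corollary}

\begin{proof}
Let $\omega'$ be obtained by adding $m-1$ points to $\omega$, and let one more point move from $x_0\in B_n$ to $x_0+e$, with $|e|\leq1$. We take $V=V_{\omega'}$ and $U_s=u(\cdot-x_0-se)$. Then $V\leq u_1(\omega(B_{n+5})+m)$ in $B_4(x_0)$, and
$$\int(\partial_s^jU_s)\,\varphi\widetilde\varphi\,dx=\int U_s\,(e\cdot\nabla)^j(\varphi\widetilde\varphi)\,dx .$$
So Hypothesis \ref{HypU} holds with $K=C_mK_n(\omega)$. The function $s\mapsto\Phi(\omega'+\delta_{x_0+se})$ is Lipschitz continuous, with derivative $-\sum_kf(E_k)E_k'$. Proposition \ref{crossing} gives
\begin{equation}
\label{move}
|\Phi(\omega'+\delta_{x_0+e})-\Phi(\omega'+\delta_{x_0})|
\leq C_m\Big(\frac{K_n^3}{\eps}\Big)^{d+1}\|f\|_{L^1}+\eps\int_0^1D(\omega'+\delta_{x_0+se},B_{n+5})\,ds.
\end{equation}

Given $y,z\in B_n^m$, we move the points from $y_j$ to $z_j$ one at a time, along segments. Each segment lies in $B_n$, by convexity, and we cut it into $2n$ equal pieces, of length at most $1$. Setting
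$$x^{j,t}=(z_1,\dots,z_{j-1},(1-t)y_j+tz_j,y_{j+1},\dots,y_m)$$
and applying \eqref{move} to each piece, we get
$$|\Phi(\omega+\delta_y)-\Phi(\omega+\delta_z)|\leq
C_mn\Big(\frac{K_n^3}{\eps}\Big)^{d+1}\|f\|_{L^1}+2n\eps\sum_{j=1}^m\int_0^1D(\omega+\delta_{x^{j,t}},B_{n+5})\,dt .$$
One of the numbers $t$, $1-t$ is at least $1/2$. Hence for every $h\geq0$ we have
$$\int_{B_n^m}\int_{B_n^m}h(x^{j,t})\,dy\,dz\leq2^d|B_n|^m\int_{B_n^m}h(x)\,dx .$$
It remains to integrate with respect to $y$ and $z$, and to use $|B_n|\leq Cn^d$.
\end{proof}

\section{Integration by parts and the Wegner estimate}
\label{sect:wegner}

We set $w(x)=-x\cdot\nabla u(x)$, which is nonnegative by Hypothesis \ref{Hyp}(3). The first lemma provides the nondegeneracy of the eigenvalues along dilations.

\begin{Lemma}
\label{virial}
Let $\psi$ be a real normalized eigenfunction of $H_\omega$, with eigenvalue $E\leq E_+$. Then
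$$\mathcal V(\psi):=2\int|\nabla\psi|^2\,dx+\sum_{X\in\omega}\int w(x-X)\,\psi^2\,dx\geq c\,E .$$
\end{Lemma}

\begin{proof}
Let $X\in\omega$. An integration by parts gives
\begin{align*}
\int w(x-X)\psi^2\,dx&=\int u(x-X)\big(d\,\psi^2+2\psi\,(x-X)\cdot\nabla\psi\big)\,dx\\
&\geq\frac{d\,u_0}2\int_{B_{r_0}(X)}\psi^2\,dx-\frac{2u_1}{d}\int_{B_1(X)}|\nabla\psi|^2\,dx .
\end{align*}
Combining this with the Poincar\'e inequality in $B_3(X)$, we obtain
\begin{equation}
\label{poinc}
\int_{B_3(X)}\psi^2\,dx\leq C\int w(x-X)\psi^2\,dx+C\int_{B_3(X)}|\nabla\psi|^2\,dx .
\end{equation}
Let $\chi\in C_c^\infty(B_3(X))$ be a standard cutoff function, equal to $1$ in $B_2(X)$. Multiplying the eigenvalue equation by $\chi^2\psi$ we find
$$\int|\nabla(\chi\psi)|^2\,dx+\int(V_\omega-E)\chi^2\psi^2\,dx=\int|\nabla\chi|^2\psi^2\,dx,$$
and therefore
\begin{equation}
\label{cacc}
\int_{B_2(X)}V_\omega\psi^2\,dx\leq C\int_{B_3(X)}\psi^2\,dx .
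\end{equation}
Choose a maximal family of points of $\omega$ with mutual distances at least $1$. The balls $B_2(X)$ centered at these points cover the set $\{V_\omega\neq0\}$, and the overlap of the balls $B_3(X)$ is bounded in terms of $d$. Summing \eqref{cacc} and \eqref{poinc} over the family, and recalling that $w\geq0$, we get $\int V_\omega\psi^2\,dx\leq C\mathcal V(\psi)$. The statement follows from $E=\int(|\nabla\psi|^2+V_\omega\psi^2)\,dx$.
\end{proof}

\begin{Proposition}
\label{IBP}
For every $L_0\geq12$, inequality \eqref{parts} holds.
\end{Proposition}

\begin{proof}
Fix $Y\in\T_1^n$ and consider the configuration $\delta_{LY}$ in $\T_L$. The corresponding Hamiltonian is unitarily equivalent to the operator in $L^2(\T_1)$
$$H(L)=-L^{-2}\Delta+\sum_{j=1}^nu(L(\cdot-Y_j)).$$
We have $-LH'(L)=-2L^{-2}\Delta+\sum_jw(L(\cdot-Y_j))$. By \eqref{HF}, $-LE_k'(L)=\mathcal V(\psi_k)$ for a.e. $L$. Since $f$ is supported in $[a,E_+]$, Lemma \ref{virial} yields
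\begin{equation}
\label{dil}
L\frac{d}{dL}\Phi(\delta_{LY})=\sum_kf(E_k)\,\mathcal V(\psi_k)\geq c\,a\,D(\delta_{LY})\qquad\text{for a.e. }L.
\end{equation}

Set $\phi_n(L)=\int_{\T_1^n}\Phi(\delta_{LY})\,dY$ and $p_n(L)=e^{-\rho L^d}(\rho L^d)^n/n!$, so that $\E\Phi=\sum_np_n\phi_n$. By Fubini's theorem each $\phi_n$ is absolutely continuous and nondecreasing, and by \eqref{dil}
$$\sum_np_nL\phi_n'\geq c\,a\,\E D\qquad\text{for a.e. }L.$$
Moreover $Lp_n'=d(n-\rho L^d)p_n$. Hence, by \eqref{div},
$$\sum_nLp_n'\phi_n=-d\rho L^d\,\Xi(L).$$
We integrate $(p_n\phi_n)'$ over $[L_0,2L_0]$ and sum over $n$. This is legitimate because $\phi_n'\geq0$ and the functions $\phi_n$ are bounded uniformly in $n$, by \eqref{crude}. We obtain
$$\E\Phi\big|_{L=2L_0}-\E\Phi\big|_{L=L_0}\geq\int_{L_0}^{2L_0}\big(c\,a\,\E D-d\rho L^d\,\Xi(L)\big)\,\frac{dL}L .$$
By \eqref{crude} the left hand side is at most $CL_0^d\|f\|_{L^1}$.
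\end{proof}

It remains to estimate $\Xi$. Corollary \ref{osc} only compares configurations with the same number of points. The next lemma connects different numbers of points. Its proof rests on the usual IMS localization formula.

\begin{Lemma}
\label{barrier}
There are an integer $M\leq C$ and an open set $Z\subset B_4^M$ with $|Z|\geq c$ such that
$$\Phi(\omega+\delta_z)\leq\Phi(\omega+\delta_{y'})$$
for every configuration $\omega$, every $z\in Z$ and every $y'\in B_1^{M+1}$.
\end{Lemma}

\begin{proof}
Fix smooth functions $\chi,\widetilde\chi$ such that $\chi^2+\widetilde\chi^2=1$, $\chi=0$ in $B_2$ and $\widetilde\chi=0$ outside $B_3$. Set $\kappa=E_++\sup(|\nabla\chi|^2+|\nabla\widetilde\chi|^2)$. Cover $B_3$ by balls $B_{r_0/2}(p_i)$, $i=1,\dots,I$, with $p_i\in B_3$. Let $J=\lceil\kappa/u_0\rceil$ and
$$M=IJ,\qquad Z=\prod_{i=1}^I\big(B_{r_0/2}(p_i)\big)^J .$$
For $z\in Z$ we have $V_{\delta_z}\geq Ju_0\geq\kappa$ in $B_3$. For $y'\in B_1^{M+1}$, the potential $V_{\delta_{y'}}$ vanishes outside $B_2$.

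Let $0\leq E\leq E_+$, and let $q$ be the quadratic form of $H_\omega-E$. For real $\psi\in H^1(\T_L)$,
$$q(\chi\psi)+q(\widetilde\chi\psi)=q(\psi)+\int(|\nabla\chi|^2+|\nabla\widetilde\chi|^2)\psi^2\,dx,
\qquad q(\widetilde\chi\psi)\geq-E_+\int_{B_3}\psi^2\,dx.$$
It follows that
$$q(\chi\psi)+\int V_{\delta_{y'}}(\chi\psi)^2\,dx=q(\chi\psi)\leq q(\psi)+\kappa\int_{B_3}\psi^2\,dx
\leq q(\psi)+\int V_{\delta_z}\psi^2\,dx .$$
So multiplication by $\chi$ maps any subspace on which the form of $H_{\omega+\delta_z}-E$ is negative definite, injectively, into a subspace on which the form of $H_{\omega+\delta_{y'}}-E$ is negative definite. By the min-max principle, $\nu(E,\omega+\delta_z)\leq\nu(E,\omega+\delta_{y'})$. We multiply by $f(E)$ and integrate.
\end{proof}

\begin{Proposition}
\label{shift}
For every $L\geq12$ and $\theta\in(0,1]$,
$$\Xi(L)\leq C\theta^{-d-1}\|f\|_{L^1}+C\theta\,L^{-d}\,\E D .$$
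\end{Proposition}

\begin{proof}
Set
$$G(\omega)=\int_{B_1}\big(\Phi(\omega)-\Phi(\omega+\delta_x)\big)\,dx\geq0,$$
so that $\E G=|B_1|\,\Xi(L)$. Let $M$ be given by Lemma \ref{barrier}. By \eqref{crude}, the event $\{\#\omega<M\}$ contributes to $\E G$ at most $CL^d\,\PP(\#\omega<M)\|f\|_{L^1}\leq C\|f\|_{L^1}$.

\medskip
\emph{Step 1. The $M$ nearest points.} Let $R(\omega)$ be the distance from the origin to the nearest point of $\omega$, with $R=\sqrt d\,L/2$ for the empty configuration. Let $n(\omega)$ be the least integer not smaller than $\max\{4,R(\omega)\}$. If $n(\omega)=n\geq5$, then $B_{n-1}$ contains no point of $\omega$, and $n-1<\sqrt d\,L/2$. So $B_{n-1}$ contains a cube of side $2(n-1)/\sqrt d$, and
\begin{equation}
\label{tail}
\PP(n(\omega)=n)\leq Ce^{-cn^d},\qquad n\geq4 .
\end{equation}
Almost surely on $\{\#\omega\geq M\}$, exactly $M!$ ordered $M$-tuples consist of the $M$ points nearest to the origin. Hence \eqref{Mecke} gives
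\begin{equation}
\label{nearest}
\E\big[G\,\one_{\{\#\omega\geq M\}}\big]=\frac{\rho^M}{M!}\,\E\int_{B_{R(\omega)}^M}G(\omega+\delta_y)\,dy
\leq\frac{\rho^M}{M!}\,\E\int_{B_{n(\omega)}^M}G(\omega+\delta_y)\,dy .
\end{equation}

\medskip
\emph{Step 2. From insertion to displacements.} Let $n\geq4$, $y\in B_n^M$, $x\in B_1$, $z\in Z$ and $y'\in B_1^{M+1}$. By Lemma \ref{barrier},
\begin{align*}
\Phi(\omega+\delta_y)-\Phi(\omega+\delta_y+\delta_x)\leq{}&|\Phi(\omega+\delta_y)-\Phi(\omega+\delta_z)|\\
&+|\Phi(\omega+\delta_{y'})-\Phi(\omega+\delta_y+\delta_x)| .
\end{align*}
In each term on the right, the two configurations have the same number of points. We integrate with respect to $y$ and $x$, and average with respect to $z$ and $y'$, to get
$$\int_{B_n^M}G(\omega+\delta_y)\,dy\leq C\big(O_{M,n}(\omega)+O_{M+1,n}(\omega)\big).$$
Let $p=2d(M+1)+1$. We apply Corollary \ref{osc} with
$$\eps=\theta\,n^{-p-d-2}\,K_n(\omega)^{-M-1}.$$
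For a suitable exponent $\beta=\beta(d,M)$ this yields
\begin{equation}
\label{twoterms}
\begin{aligned}
\int_{B_n^M}G(\omega+\delta_y)\,dy\leq{}&C\theta^{-d-1}\,(nK_n)^\beta\,\|f\|_{L^1}\\
&+C\theta\,n^{-d-2}\sum_{m=M}^{M+1}K_n^{-m}\int_{B_n^m}D(\omega+\delta_x,B_{n+5})\,dx .
\end{aligned}
\end{equation}

\medskip
\emph{Step 3. Expectations.} We multiply \eqref{twoterms} by $\one_{\{n(\omega)=n\}}$, take expectations and sum over $n\geq4$.

The variable $K_n-1$ is Poisson, with mean at most $Cn^d$, so $\E K_n^{2\beta}\leq Cn^{2d\beta}$. By \eqref{tail} and the Cauchy--Schwarz inequality, the first term contributes at most $C\theta^{-d-1}\|f\|_{L^1}$.

In the second term we drop the indicator function. If $x\in B_n^m$ and $\omega'=\omega+\delta_x$, then $\omega'(B_n)\leq mK_n(\omega)$, so that $K_n(\omega)^{-m}\leq m^m\,\omega'(B_n)^{-m}$. A configuration $\omega'$ has at most $\omega'(B_n)^m$ ordered $m$-tuples of points in $B_n$. Therefore \eqref{Mecke} and \eqref{transl} give
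$$\E\Big[K_n^{-m}\int_{B_n^m}D(\omega+\delta_x,B_{n+5})\,dx\Big]\leq\Big(\frac m\rho\Big)^m\,\E D(\omega,B_{n+5})\leq Cn^dL^{-d}\,\E D .$$
Since $\sum_nn^{-2}<\infty$, the second term contributes at most $C\theta L^{-d}\E D$. In view of \eqref{nearest}, the proof is complete.
\end{proof}

We can now state the Wegner estimate. From here on $u$ is again any function satisfying Hypothesis \ref{Hyp}, normalized as in Section \ref{sect:prel}.

\begin{Theorem}
\label{Wegner}
For every $L_0\geq12$, every $a\in(0,E_+)$ and every continuous $f\geq0$ supported in $[a,E_+]$,
\begin{equation}
\label{weg}
\int_{L_0}^{2L_0}\E\,\Tr f(H_\omega)\,\frac{dL}L\leq C\,a^{-d-2}\,L_0^d\,\|f\|_{L^1},
\end{equation}
where $H_\omega$ acts in $L^2(\T_L)$.
\end{Theorem}

\begin{proof}
By Lemma \ref{smooth}, \eqref{crude} and dominated convergence, we may assume that $u$ is one of the functions $v_n$. Let $W$ be the left hand side of \eqref{weg}, which is finite by \eqref{crude}. Propositions \ref{IBP} and \ref{shift} give
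$$c\,a\,W\leq C\theta^{-d-1}L_0^d\|f\|_{L^1}+C\theta\,W,\qquad0<\theta\leq1 .$$
Choose $\theta=c'a$, with $c'$ so small that $c'E_+\leq1$ and $Cc'\leq c/2$. Then the last term is absorbed by the left hand side, and \eqref{weg} follows.
\end{proof}

The average over $L$ cannot simply be omitted. For fixed $L$ the torus is empty with positive probability, so that the mean spectral measure has atoms.

\begin{proof}[Proof of Theorem \ref{main}]
We divide \eqref{weg} by $L_0^d$ and let $L_0\to\infty$. By \eqref{limit},
$$\int f\,dN\leq Ca^{-d-2}\|f\|_{L^1}$$
for every continuous $f\geq0$ supported in $[a,E_+]$. Since $a>0$ is arbitrary, the restriction of $dN$ to $(0,E_+)$ has a density, bounded by $CE^{-d-2}$ at a.e. $E$. This gives the stated inequality. Finally, $V_\omega\geq0$ implies that $N$ vanishes in $(-\infty,0)$ and that $N(E)\leq CE^{d/2}$ for $E>0$. So $dN$ has no atom at $0$, and it is absolutely continuous.
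\end{proof}

The same estimates control the dependence on the intensity, which we now display in the notation.

\begin{Corollary}
\label{intensity}
The function $(E,\rho)\mapsto N_\rho(E)$ is locally Lipschitz continuous in $(0,\infty)^2$.
\end{Corollary}

\begin{proof}
Let $\rho<\rho'$ belong to a fixed compact subset of $(0,\infty)$, and let $u$ be smooth at first. Differentiating the weights $p_n$ with respect to the intensity and using \eqref{div}, we find $\partial_\rho\,\E\Phi=-L^d\,\Xi(L)$, which is the Margulis--Russo formula for Poisson processes. By Proposition \ref{shift} with $\theta=1$ and Theorem \ref{Wegner},
$$0\leq\int_{L_0}^{2L_0}L^{-d}\big(\E_\rho\Phi-\E_{\rho'}\Phi\big)\,\frac{dL}L\leq C\,a^{-d-2}(\rho'-\rho)\|f\|_{L^1}.$$
By Lemma \ref{smooth} this holds for general $u$. Letting $L_0\to\infty$ we get
$$0\leq\int f\,(N_\rho-N_{\rho'})\,dE\leq Ca^{-d-2}(\rho'-\rho)\|f\|_{L^1}.$$
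Both $N_\rho$ and $N_{\rho'}$ are continuous, so $0\leq N_\rho-N_{\rho'}\leq Ca^{-d-2}(\rho'-\rho)$ in $(a,E_+)$. Together with Theorem \ref{main}, this proves the statement.
\end{proof}

\section{Examples}
\label{sect:examples}

\subsection{Soft obstacles}

Let $S\subset\R^d$ be compact and star-shaped with respect to one of its interior points, and let $u=\lambda\one_S$ with $\lambda>0$. A translation of $u$ does not change the law of $V_\omega$, so we may assume that this point is the origin. Then Hypothesis \ref{Hyp} holds, and Theorem \ref{main} applies for every height $\lambda$ and every intensity. The same is true for every bounded, radial, nonincreasing $u\geq0$ with compact support and positive integral.

In all the cases covered by Hypothesis \ref{Hyp} one has the Lifshitz bound $N(E)\leq\exp(-cE^{-d/2})$ for small $E>0$, see \cite{PF}. For $1\leq p<\infty$ and large $j$, Theorem \ref{main} then gives
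$$\int_{2^{-j-1}}^{2^{-j}}N'(E)^p\,dE\leq\big(C\,2^{j(d+2)}\big)^{p-1}\exp(-c\,2^{jd/2}).$$
The right hand side is summable. Hence $N'\in L^p_{loc}(\R)$ for every finite $p$, and $N$ is H\"older continuous with every exponent less than $1$ up to the edge of the spectrum.

\subsection{Alloy type potentials that change sign}

Proposition \ref{crossing} reduces the Wegner estimate to a lower bound for the $\ell^1$ norm of the gradient of the eigenvalues. We illustrate this on another model without monotonicity.

Let $u$ be a real bounded function, of arbitrary sign, that vanishes for $|x|\geq1$. Let $\ell>0$, let $L\geq12$ be an integer multiple of $\ell$, and consider in $L^2(\T_L)$
$$H=-\Delta+V,\qquad V=\sum_{j\in\ell\Z^d/L\Z^d}q_j\,u(\cdot-j).$$
The $q_j$ are independent, and have a common bounded density $g$ supported in $[-1,1]$.

For an interval $I$ of negative energies, and under additional regularity assumptions on $g$, Klopp \cite{K} proved a Wegner bound of order $|I|L^{2d}$. Hislop and Klopp \cite{HK} proved one of order $|I|^\alpha L^d$, for every $\alpha<1$. Using their vector field we obtain a bound that is linear in both factors.

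\begin{Proposition}
For every $a\in(0,1]$ and every continuous $f\geq0$ with compact support in $(-\infty,-a]$,
$$\E\,\Tr f(H)\leq C\,a^{-d-2}\,L^d\,\|f\|_{L^1},$$
where $C$ depends only on $d$, $\ell$, $\|u\|_\infty$ and $\|g\|_\infty$.
\end{Proposition}

\begin{proof}
In this proof all constants depend only on the quantities in the statement. Since $|V|\leq C$, we may assume that $f$ is supported in $[-C-1,-a]$. Set
$$\sigma_{jk}=2\Big|\int u(x-j)\,\psi_k^2\,dx\Big|,\qquad m_{jk}=\int_{B_4(j)}\psi_k^2\,dx .$$
If $E_k\leq-a$, then $\int V\psi_k^2\,dx\leq-a$, and so $\sum_j\sigma_{jk}\geq2a$. Moreover $\sum_jm_{jk}\leq C_2$, for some constant $C_2\geq1$. With $\eps=a/C_2$ we get $\sum_j(\sigma_{jk}-\eps m_{jk})^+\geq a$, whence
$$a\,\Tr f(H)\leq\sum_j\sum_kf(E_k)\,(\sigma_{jk}-\eps m_{jk})^+ .$$
Fix $j$ and all the couplings except $q_j=2s-1$. The family $U_s=(2s-1)u(\cdot-j)$ satisfies Hypothesis \ref{HypU} with $x_0=j$ and $K\leq C$. By \eqref{HF}, $|E_k'(s)|=\sigma_{jk}$ for a.e. $s$. The density of $s$ is at most $2\|g\|_\infty$. So, by Proposition \ref{crossing}, the expectation of the $j$-th term is at most $C\eps^{-d-1}\|f\|_{L^1}$. There are $(L/\ell)^d$ such terms, and the statement follows.
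\end{proof}

\end{document}
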